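\documentclass[12pt]{amsart}
\usepackage{amssymb}
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}[lem]{Proposition}
\numberwithin{equation}{section}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\RR}{\mathcal R}
\newcommand{\CC}{\mathcal C}
\newcommand{\EE}{\mathcal E}
\newcommand{\LL}{\mathcal L}
\newcommand{\BB}{\mathcal B}
\newcommand{\tl}{\tilde}
\newcommand{\eps}{\varepsilon}
\newcommand{\head}[1]{\medskip\noindent{\bf #1}}

\begin{document}

\title[Renormalization with arbitrary exponents]{The Attractor of Renormalization and Rigidity of Circle Maps with Arbitrary Critical Exponents}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For every real exponent $\alpha>1$ we construct the horseshoe attractor of the renormalization of critical circle maps. It attracts, at a universal geometric rate, all maps of class $C^{2+\nu}$ with irrational rotation number. We also prove smooth rigidity for maps with finitely many critical points of arbitrary real orders: for every irrational rotation number, a conjugacy which matches the critical points and their orders is a $C^1$ diffeomorphism. The proofs rest on a M\"obius invariant energy which is monotone under power maps.
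\end{abstract}
\maketitle

\section{Introduction}

Numerical experiments of the early 1980s \cite{FKS,ORSS} indicated that the fine geometry of a circle homeomorphism with a critical point depends only on the rotation number and on the order of that point. Renormalization was introduced to explain this universality. The known proofs of its convergence pass through holomorphic dynamics, which ties them to odd integer orders and their small perturbations. The phenomenon itself is expected for every real order.

Fix $\nu\in(0,1)$ and put $P_\alpha(x)=x|x|^{\alpha-1}$. By a {\it multicritical circle map} we mean an orientation preserving circle homeomorphism $f$ which is a $C^{2+\nu}$ diffeomorphism outside a finite nonempty set of critical points, and which near each critical point $c$ has the form
$$f=\phi\circ P_\alpha\circ\psi,\qquad \psi(c)=0 .$$
Here $\phi,\psi$ are local $C^{2+\nu}$ diffeomorphisms, and the {\it exponent} $\alpha=\alpha(c)>1$ is real. If there is only one critical point, $f$ is a {\it critical circle map}. The rotation number $\rho(f)=[r_0,r_1,\ldots]$ is always assumed irrational, and $q_n$ are the denominators of its convergents. Two maps have the {\it same signature} if an orientation preserving conjugacy $h$ matches their critical points and preserves the exponents. For critical circle maps this just means equal rotation numbers and exponents.

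The renormalization operator $\RR$ acts on commuting pairs (see \S\ref{prelim}). Let $\sigma$ be the shift on $\Sigma=\mathbb N^{\mathbb Z}$. Building on the work of de~Faria \cite{dF}, Yampolsky proved:

\head{Theorem \cite{Ya1}.} {\sl For $\alpha=3$ there is an invariant set of commuting pairs on which $\RR$ is conjugate to $\sigma$. Its closure attracts all pairs of the Epstein class with irrational rotation number.}

\medskip
For analytic maps with odd exponents, this horseshoe is hyperbolic \cite{Ya2,Ya3}, renormalizations converge geometrically \cite{dFdM2,KY}, and conjugacies are $C^1$ \cite{KT}. Convergence and rigidity were extended to $C^3$ maps of bounded type by Guarino and de~Melo \cite{GdM}, and to $C^4$ maps of any type by Guarino, Martens and de~Melo \cite{GMdM}. The latter paper lists three open cases: $C^3$ maps of unbounded type, maps of class $C^{2+\nu}$, and non-integer exponents. Gorbovickis and Yampolsky \cite{GY1} treated analytic maps of bounded type whose exponent is close to an odd integer.

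Less is known for several critical points (see the survey \cite{dFG}). Estevez and de~Faria \cite{EdF} showed that $h$ is quasisymmetric. For bounded type, smooth rigidity holds for analytic maps and for $C^3$ maps with two cubic points \cite{ESY,GY2}. For unbounded type there are results on two critical points which assume the convergence of renormalization \cite{EG,Es}.

We remove the restrictions on the exponents, on the type and on the number of critical points, and lower the smoothness to $C^{2+\nu}$.

\head{Theorem A.} {\sl Let $\alpha>1$ be real. There is an injective map $\mathbf r\mapsto\zeta_{\mathbf r}$ from $\Sigma$ to the commuting pairs with exponent $\alpha$ such that
$$\rho(\zeta_{\mathbf r})=[r_0,r_1,\ldots],\qquad \RR\zeta_{\mathbf r}=\zeta_{\sigma\mathbf r}.$$
Its image $\mathcal I$ is precompact, and the closure of $\mathcal I$ is the attractor of renormalization. More precisely, there is $\lambda=\lambda(\alpha,\nu)<1$ such that every critical circle map $f$ with exponent $\alpha$ satisfies
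$$\dist(\RR^nf,\RR^n\zeta)\le C(f)\lambda^n\quad\text{for all }\zeta\in\mathcal I\text{ with }\rho(\zeta)=\rho(f).$$}

The main step is the following statement.

\head{Local Rigidity Theorem.} {\sl Let $f,\tl f$ be multicritical circle maps with the same signature, and $h$ the corresponding conjugacy. At each critical point $c$ there is $A>0$ such that
$$h(x)-h(c)=A(x-c)\bigl(1+O(|x-c|^\beta)\bigr).$$
The number $\beta>0$ depends only on the exponents and on $\nu$.}

\medskip
To prove it we assign to $h$ an energy $E_X(h)$, in which a finite set $X$ serves as a cutoff. If $X$ is a piece of an orbit, then $X$ and $f(X)$ differ in one point, so $E_{f(X)}(h)-E_X(h)$ is bounded. The same difference can be computed from the equation $h=\tl f\circ h\circ f^{-1}$. The diffeomorphic factors of $f$ and $\tl f$ contribute a bounded amount. A power map contributes, at every scale, a positive amount which measures how far $h$ is from being linear. These amounts are therefore summable, and a localized form of the argument shows that they decay geometrically.

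\head{Theorem B.} {\sl For multicritical circle maps with the same signature, the $n$-th renormalizations at corresponding critical points are at distance $O(\lambda^n)$. The number $\lambda<1$ depends only on the exponents and on $\nu$.}

\head{Theorem C.} {\sl For multicritical circle maps with the same signature, $h$ is a $C^1$ diffeomorphism. If $\log q_n=O(n)$, which holds for almost every rotation number, then $h'$ is H\"older continuous.}

\medskip
A $C^1$ conjugacy preserves the signature, so Theorem C is a complete $C^1$ classification. By Avila's examples \cite{Av}, $h'$ need not be H\"older for every rotation number, even for analytic maps. We do not address the hyperbolicity of $\RR$ for non-integer exponents, or parabolic renormalization on the closure of $\mathcal I$.

The energy is modelled on Bonahon's intersection number of Liouville currents \cite{Bo} and on the $H^{3/2}$ form of the Weil--Petersson metric \cite{NV}, although no result about these is used. The real bounds of \S\ref{prelim} follow Herman and \'Swi\c{a}tek \cite{He,Sw} and the versions in \cite{dFdM1,EdF,EdFG}. Section \ref{parab} adapts Yoccoz's lemma on almost parabolic maps (see \cite{dFdM1}) and its refinement by Khanin and Teplinsky \cite{KT}. The passage from local to global rigidity also follows the strategy of \cite{dFdM1,KT}. We prove these estimates here because we need them uniformly and in lower smoothness.

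\section{Preliminaries}\label{prelim}

\noindent{\bf Some notation.}
The circle is $\mathbf T=\mathbb R/\pi\mathbb Z$, and $[x,y]$ is the shorter arc between $x$ and $y$. Fix a cyclically ordered list of exponents $\alpha_k$ and points $c_k\in\mathbf T$. Fix a circle homeomorphism $F$ which equals $P_{\alpha_k}$ near $c_k$ in the coordinate $\tan(x-c_k)$, and is a $C^\infty$ diffeomorphism elsewhere. We write $d(\cdot)$ for the distance to $\{c_k\}$.

Let $\CC_M$ be the set of maps $f=\phi\circ F$ with irrational rotation number, where $\phi$ is a circle diffeomorphism and $\phi^{\pm1}$ have $C^{2+\nu}$ norm at most $M$. Every multicritical map with these exponents is $C^{2+\nu}$ conjugate to a map in some $\CC_M$. Indeed, extend the charts $c_k+\arctan\psi$ to a circle diffeomorphism, conjugate by it, and put $\phi=f\circ F^{-1}$. The number $M$ is controlled by the sizes and norms of the charts and by the bounds on $f$ outside them. Such conjugacies do not affect our theorems. So from now on $f=\phi\circ F$ and $\tl f=\tl\phi\circ F$ lie in $\CC_M$, and $h$ fixes every $c_k$.

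A constant is {\it universal} if it depends only on $F$ and $\nu$. The symbols $\lesssim$, $\asymp$, $O(\cdot)$ and $C$ involve universal constants. Such estimates are asserted for $n\ge n_0(M)$, and for arcs shorter than a length depending on $M$. We write $O_M(\cdot)$ when the constant depends on $M$. The letters $\lambda\in(0,1)$ and $\gamma>0$ denote universal numbers which may change from line to line.

Let $\mu$ be the invariant probability measure of $f$, and put
$$\theta_n=|q_n\rho-p_n|=\mu[x,f^{q_n}x],\qquad \delta_n(x)=|[x,f^{q_n}x]|,$$
where $p_n/q_n$ are the convergents. Then $\theta_{n-1}=r_n\theta_n+\theta_{n+1}$. An orbit segment of $q_{n+1}$ points cuts the circle into arcs of measure $\theta_n$ or $\theta_n+\theta_{n+1}$. An arc $J$ has {\it level $n$} if $\theta_n\le\mu(J)\lesssim\theta_n$. Its first $O(q_{n+1})$ iterates then have bounded overlap. A pair $(x,y)$ has {\it depth $m$} if $\theta_{m+1}<\mu[x,y]\le\theta_m$. The depth of a point $x$ near a critical point $c$ is the depth of $(c,x)$.

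\head{Commuting pairs.}
A normalized commuting pair $\zeta=(\eta,\xi)$ consists of increasing homeomorphisms $\eta$ of $[0,1]$ and $\xi$ of $[\eta(0),0]$ onto their images, with $\eta(0)<0$ and $\xi(0)=1$, having extensions which commute near $0$. It has exponent $\alpha$ if both maps have a single critical point, at $0$, with this exponent.

The {\it height} of $\zeta$ is the number $r$ with $\eta^{r+1}(1)<0<\eta^r(1)$. The pair $\RR\zeta$ is obtained by conjugating
$$(\eta^r\circ\xi|[\eta(0),0],\ \eta|[0,\eta^r(1)])$$
by $x\mapsto x/\eta(0)$. The successive heights form the continued fraction $\rho(\zeta)$. We use the $C^0$ distance
$$\dist(\zeta,\tl\zeta)=\sup_{0\le x\le1}\Bigl(|\eta(x)-\tl\eta(x)|+|\xi(\eta(0)x)-\tl\xi(\tl\eta(0)x)|\Bigr).$$
The $n$-th renormalization $\RR^nf$ at a critical point $c$ is the pair $(f^{q_n},f^{q_{n-1}})$ in the affine coordinate which sends $c$ to $0$ and $f^{q_{n-1}}(c)$ to $1$. Its rotation number is $[r_n,r_{n+1},\ldots]$.

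\head{Distortion.}
For a diffeomorphism $g$ of an interval put
$$K_g(x,y)=\log\frac{(gx-gy)^2}{(x-y)^2g'(x)g'(y)}.$$
This vanishes for M\"obius maps, and $K_{g\circ k}(x,y)=K_g(kx,ky)+K_k(x,y)$. The logarithm of the distortion of a cross-ratio is a signed sum of four values of $K_g/2$. Taylor's formula gives $\partial_xK_\phi=O_M(|x-y|^\nu)$. On an arc $J$ with $|J|\lesssim d(J)$, a direct computation for the power map gives
\begin{equation}\label{KF}
|\partial_xK_F|\lesssim\frac{|x-y|}{d(J)^2},\qquad K_F\ge\Bigl(\frac1{Cd(J)^2}-C\Bigr)|x-y|^2 .
\end{equation}

For consecutive arcs $L,J,R$ with union $\hat J$ let $p=|L||R|/(|L\cup J||J\cup R|)$. The Schwarzian derivative of $F$ is bounded above. So if $\hat J$ has no critical points, $f$ multiplies $p$ by at most $\exp O_M(|\hat J|^{1+\nu})$. In any case it multiplies $p$ by a bounded factor, because $\sup_If'\lesssim|fI|/|I|$ on each arc $I$. Thus, if the arcs $f^j\hat J$, $j<i$, have bounded overlap, we have two standard tools \cite[Ch.~IV]{MvS}:
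\begin{itemize}
\item the {\it cross-ratio inequality}: $f^i$ multiplies $p$ by at most a bounded factor;
\item the {\it Koebe principle}: if $f^i|\hat J$ is a diffeomorphism and $|f^iL|,|f^iR|\gtrsim|f^iJ|$, then $f^i$ has bounded distortion on $J$.
\end{itemize}
The bounds are universal if all the arcs are short, and depend on $M$ otherwise.

\head{Real bounds.}

\begin{lem}\label{real}
{\rm(a)} $\delta_n(f^{q_n}x)\asymp\delta_n(x)$. Consequently $|J|\asymp\delta_n(x)$ if $x\in J$ and $J$ has level $n$. Moreover $\delta_{n+k}(x)\lesssim\lambda^k\delta_n(x)$.

{\rm(b)} Let $J$ have level $n$ and $0\le i\lesssim q_{n+1}$. Then $Df^i\lesssim|f^iJ|/|J|$ on $J$, and $|J'|/|J|\lesssim(|f^iJ'|/|f^iJ|)^\gamma$ for arcs $J'\subset J$. If $x\in J$ and $d(f^jx)\gtrsim|f^jJ|$ for all $j<i$, then $Df^i(x)\asymp|f^iJ|/|J|$.

{\rm(c)} $\delta_{n+1}(c)\asymp\delta_n(c)$ at each critical point $c$.

{\rm(d)} $\sum_{j<q_{n+1}}\min\bigl(1,\delta_n(f^jx)/d(f^jx)\bigr)^{3/2}\lesssim1$.
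\end{lem}

\begin{proof}
(a) Let $T=f^{q_n}$, and let $p(x)$ be the cross-ratio of the arcs cut out by $T^{-1}x,x,Tx,T^2x$. It suffices to show $p\gtrsim1$ everywhere. If $x_0$ minimizes $\delta_n$, then $p(x_0)\ge1/4$. By the cross-ratio inequality, $p(T^{-k}x_0)\gtrsim1$ for $k\le3$. Hence $\delta_n$ is comparable to its minimum on $[T^{-3}x_0,x_0]$, and $p\gtrsim1$ there. Every point enters this arc in fewer than $q_{n+1}$ steps, so $p\gtrsim1$ everywhere.

Since $\theta_n>2\theta_{n+2}$, the arc $[T^{-1}x,Tx]$ contains the corresponding arc for $n+2$ together with a neighbour of comparable length. This gives the geometric decay.

The argument uses only the order of orbits. We first run it with constants depending on $M$, and find that $\max\delta_n\to0$ uniformly in $\CC_M$. In particular $f$ is conjugate to a rotation, which is Yoccoz's theorem \cite{Yo}. For $n\ge n_0(M)$ all arcs involved are then short, and a second run gives universal constants.

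(b) Enlarge $J$ by an arc of measure $\theta_n$ on each side. The enlarged arc hits a critical point boundedly many times. Between these times the distortion is bounded, by (a) and the Koebe principle. At the exceptional times use the three assertions for $i=1$, which are elementary properties of $P_\alpha$.

(c) Let $J'=[c,f^{q_{n+1}}c]$, and let $J$ be the arc of $\mu$-radius $\theta_n$ about $c$. By (a), $f^{q_{n+1}}$ changes $|J'|/|J|$ by a bounded factor. The first step raises this ratio to the power $\alpha(c)$, up to a bounded factor. By (b) the remaining steps increase it at most boundedly. Since $\alpha(c)>1$, we get $|J'|\gtrsim|J|$. The opposite bound follows from (a).

(d) Boundedly many of the points $f^jx$ have depth greater than $n$. By (a) and (c), those of depth $k\le n$ satisfy $\delta_n/d\lesssim\lambda^{n-k}$, and the sum of $\delta_n/d$ over them is bounded. The points outside a small neighbourhood of the critical set contribute $O_M(\lambda^n)$.
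\end{proof}

\begin{lem}\label{smooth}
Let $J$ have level $n$, let $i\lesssim q_{n+1}$, and let $J'\subset J$ satisfy $d(f^jJ')\gtrsim|f^jJ|$ for $j<i$. Then
$$E:=\sum_{j<i}\bigl(|f^jJ|/d(f^jJ')\bigr)^2\lesssim1 .$$
After rescaling $J$ and $f^iJ$ to unit length, we have on $J'$
$$Df^i\asymp1,\qquad|\partial_xK_{f^i}|\lesssim(E+O_M(\lambda^n))|x-y|^\nu .$$
If $|J'|\asymp|J|$, the rescaled map is bounded in $C^{2+\nu}(J')$. The hypothesis on $J'$ holds whenever $J'$ is at $\mu$-distance at least $\theta_{n+2}$ from the critical points of $f^i$.
\end{lem}

\begin{proof}
The bounds on $E$ and $Df^i$, and the last sentence, follow from Lemma \ref{real}. The bound on $\partial_xK$ follows from the chain rule, (\ref{KF}), and $\sum_j|f^jJ|^{1+\nu}=O_M(\lambda^n)$. Finally, writing $g[x,y]$ for the difference quotient,
$$\partial_xK_g=\frac{2(g'(x)-g[x,y])}{(x-y)\,g[x,y]}-\frac{g''(x)}{g'(x)} .$$
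Taking $|x-y|\asymp1$ bounds $g''$. The identity then shows that the second order Taylor remainder of $g$ is $O(|x-y|^{2+\nu})$, which is equivalent to a $C^{2+\nu}$ bound.
\end{proof}

\section{Almost parabolic maps and quasisymmetry}\label{parab}

\begin{lem}\label{pass}
Let $T$ be a diffeomorphism defined on $[x_0,x_a]$, with $Tx>x$ and $Tx_j=x_{j+1}$. Put $I_j=[x_j,x_{j+1}]$ and $m_j=1+\min(j,a-j)$. Suppose that $x_a-x_0$, $|I_0|$, $|I_{a-1}|$ and $T'$ are comparable to $1$, that $T$ is bounded in $C^{2+\nu}$, and that $K_T\ge|x-y|^2/C-\eps$. If $\eps$ is small enough in terms of the other bounds, then for some $\kappa>0$ and all $0<j<a$,
$$|I_j|\asymp m_j^{-2},\qquad|I_j|=\kappa\,\sin^{-2}(\pi j/a)\,\exp O(m_j^{-\nu}).$$
\end{lem}

\begin{proof}
For bounded $a$ this is trivial. Consider a $C^2$ limit $T$ of such maps as $a\to\infty$ and $\eps\to0$. It has an interior fixed point $p$, with $T'(p)=1$. The function
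$$Y(x)=\frac1{x-p}-\frac1{Tx-p}$$
is nonnegative and continuous, with $Y(p)=T''(p)/2$. It is strictly decreasing, because $K_T(p,x)>0$ for $x\ne p$. So $Y>0$ in the interior. Thus $p$ is the only fixed point, and $T''(p)>0$.

By compactness, for large $a$ and small $\eps$ the displacement $D(x)=Tx-x$ has a minimum $D(p)>0$ with $b=D''(p)/2\asymp1$, and $D$ is comparable to $D_0(x)=D(p)+b(x-p)^2$. On $I_j$ we have $D\asymp|I_j|$ and $|D'|\lesssim|x-p|\lesssim|I_j|^{1/2}$. By Taylor's formula,
$$D_0=|I_j|\exp O(|I_j|^{\nu/2})\quad\text{on }I_j.$$

Put $\tau(x)=\int_{-\infty}^xdy/D_0(y)$ and $L=\tau(+\infty)=\pi/\sqrt{bD(p)}$. Then
$$D_0=D(p)\sin^{-2}(\pi\tau/L)\asymp\min(\tau,L-\tau)^{-2},$$
and $\tau(x_{j+1})-\tau(x_j)=\exp O(|I_j|^{\nu/2})$. Also $\tau(x_0)\asymp1\asymp L-\tau(x_a)$. This gives $|I_j|\asymp m_j^{-2}$. Summing the increments again, we get $\tau(x_j)=j+O(m_j^{1-\nu})$ for $j\le a/2$, and the symmetric estimate for $L-\tau(x_j)$. In particular $L=a+O(a^{1-\nu})$. Substitution into the formula for $D_0$ finishes the proof.
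\end{proof}

We apply this to $T=f^{q_{n+1}}$. Its critical set $Z$ meets every closed arc of measure $2\theta_n$. By Lemma \ref{real}(b),(c), we have $\delta_{n+1}\asymp\delta_n$ on $Z$, and hence within $\mu$-distance $3\theta_{n+1}$ of $Z$. For such points put $m(x)=1$.

For any other $x$, the {\it passage} through $x$ is the longest $T$-orbit segment $x_0,\ldots,x_a$ containing $x$ such that $J'=[x_0,x_a]$ stays at $\mu$-distance at least $\theta_{n+1}$ from $Z$. If $x=x_j$, put $m(x)=m_j$. These numbers are the same for $f$ at $x$ and for $\tl f$ at $hx$.

Let $J\supset J'$ be the arc of $\mu$-radius $2\theta_n$ about $x$, rescaled to unit length. Lemma \ref{smooth} gives the bounds on $T|J'$ required in Lemma \ref{pass}. For the lower bound on $K_T$, expand it by the chain rule. The negative terms add up to $O_M(\lambda^n)$. For some $j<q_{n+1}$ the arc $f^jJ$ contains a critical point, and by (\ref{KF}) the corresponding term $K_F$ is at least $|x-y|^2/C$.

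Put $h_n(x)=\tl\delta_n(hx)/\delta_n(x)$. Lemma \ref{pass}, applied to both maps, gives
\begin{gather}
\delta_{n+1}(x)\asymp\delta_n(x)/m(x)^2,\label{yoc}\\
h_{n+1}(x_j)/h_{n+1}(x_k)=\exp O(m_j^{-\nu}+m_k^{-\nu})\qquad(0<j,k<a).\label{fine}
\end{gather}

\begin{prop}\label{qs}
The maps $h^{\pm1}$ are quasisymmetric on short arcs, with a universal constant. In particular $|h^{\pm1}J'|/|h^{\pm1}J|\lesssim(|J'|/|J|)^\gamma$ for short arcs $J'\subset J$.
\end{prop}

\begin{proof}
By (\ref{yoc}), $h_{n+1}\asymp h_n$. Let $x\in J$ and $\theta_{n+1}\le\mu(J)\le\theta_n$. Covering $J$ by consecutive arcs $[y,f^{q_{n+1}}y]$, we get $|hJ|/|J|\asymp h_n(x)$. For two arcs of equal length with a common endpoint $x$, the corresponding values of $n$ differ boundedly, by Lemma \ref{real}(a). So their images are comparable.
\end{proof}

\section{The energy of a conjugacy}

\subsection{A M\"obius invariant functional}
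Put $G(x,y)=\log|\sin(x-y)|$, and let
$$d\Lambda=G_{xy}\,dx\,dy=\sin^{-2}(x-y)\,dx\,dy$$
be the Liouville measure. A cyclically ordered finite set $X=\{x_i\}$ cuts the circle into short {\it cells} $I_i=[x_i,x_{i+1}]$. Let $\Omega_X$ be the set of pairs of points whose cells are neither equal nor adjacent. Write $a_i=x_{i-1}$, $b_i=x_{i+2}$, and for $x\in I_i$ put
$$w_i(x)=\int_{y\notin[a_i,b_i]}G_{xy}\,dy=\cot(x-a_i)+\cot(b_i-x).$$
For a symmetric function $A(x,y)$ define
\begin{multline}\label{def}
\EE_X(A)=\iint_{\Omega_X}A\,d\Lambda+\sum_i\Bigl(A(x_i,x_{i+1})-A(x_i,x_{i+2})\\
-\int_{I_i}\bigl(A(x,a_i)+A(x,b_i)-A(a_i,b_i)\bigr)w_i(x)\,dx\Bigr).
\end{multline}
Call $A$ {\it trivial} if $A=e(x)+e(y)$, with $e$ integrable and finite on $X$. For a bounded function $v$ write $\LL_vA=v(x)A_x+v(y)A_y$.

\begin{lem}\label{null}
$\EE_X$ vanishes on trivial functions and on the functions $\LL_vG$.
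\end{lem}

\begin{proof}
For a trivial function the integrals cancel and the remaining sum telescopes. For $A=\LL_vG=(v(x)-v(y))\cot(x-y)$, put $W_i(x)=\cot^2(x-a_i)-\cot^2(b_i-x)$. Then $\iint_{\Omega_X}A\,d\Lambda=\sum_i\int_{I_i}vW_i\,dx$. The last integrand in (\ref{def}) equals
$$v(x)W_i(x)-\frac{v(a_i)}{\sin^2(x-a_i)}+\frac{v(b_i)}{\sin^2(b_i-x)} .$$
So the integrals in (\ref{def}) add up to
$$\sum_i\int_{I_i}\Bigl(\frac{v(a_i)}{\sin^2(x-a_i)}-\frac{v(b_i)}{\sin^2(b_i-x)}\Bigr)dx .$$
After integrating and shifting the index, this is $\sum_i(A(x_i,x_{i+2})-A(x_i,x_{i+1}))$.
\end{proof}

The {\it energy} of a circle homeomorphism $k$ is
$$E_X(k)=\EE_X(G\circ k-G),\qquad(G\circ k)(x,y)=G(kx,ky).$$
We need to know how it changes when $k$ is replaced by $\tl g\circ k\circ g^{-1}$, where $(g,\tl g)$ is $(F,F)$ or $(\phi,\tl\phi)$. Put
$$L=G\circ g-G-\tfrac12\log g'(x)-\tfrac12\log g'(y),$$
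and define $\tl L$ in the same way from $\tl g$. The pull-back of $\Lambda$ by $g$ is $\Lambda^*=e^{-2L}\Lambda$. The pull-back of the density $w_i$ associated with $gX$ is
\begin{equation}\label{wstar}
w_i^*(x)=w_i(x)-\int_{a_i}^{b_i}(e^{-2L}-1)G_{xy}\,dy,
\end{equation}
since $\partial_x\partial_y(G\circ g-G)$ has zero integral over $y\in\mathbf T$.

For functions $v$ and $e$, to be chosen below, set
$$R=G\circ k-G-\LL_vG-e(x)-e(y),\qquad R^*=R+\tl L\circ k-L-\LL_vL .$$
Up to a trivial function, $R^*=G\circ\tl gk-G\circ g-\LL_v(G\circ g)$. Apply Lemma \ref{null} to $X$, and to $gX$ with the field $(g'v)\circ g^{-1}$. Changing variables, we obtain
\begin{equation}\label{change}
E_{gX}(\tl gkg^{-1})-E_X(k)=\iint_{\Omega_X}(R^*d\Lambda^*-R\,d\Lambda)+\sum_i\beta_i .
\end{equation}
Here $\beta_i$ is the $i$-th summand of (\ref{def}) for $(R^*,w_i^*)$, minus the same summand for $(R,w_i)$.

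The five pairs occurring in this summand will be called the {\it chords} of $I_i$. We write $\langle\cdot\rangle_i$ for the sum over the chords, averaged over $x\in I_i$. Suppose that adjacent cells of $X$, and of $gX$, are comparable. Then the chords have length $\asymp|I_i|$, and $w_i,w_i^*\lesssim1/|I_i|$. Hence
\begin{equation}\label{beta}
|\beta_i|\lesssim\bigl\langle|R^*-R|+|I_i|\,|w_i^*-w_i|\,|R|\bigr\rangle_i .
\end{equation}

\subsection{Positivity for the power map}
Now let $g=\tl g=F$ and $k=h$. Let $V=\{|\tan(x-c)|<r\}$ be an arc about a critical point $c$ of exponent $\alpha$, where $r=r(M)$ is small. On each side of $c$ we use the coordinate $s(x)=\frac12\log|\tan(x-c)|$, in which $F$ is $s\mapsto\alpha s$. For a pair $(x,y)$ put
$$u=s\circ h-s,\qquad t=s(x)-s(y),\qquad\tl t=s(hx)-s(hy)=t+u(x)-u(y).$$
We must show that $u$ converges quickly at $c$.

A pair is {\it one-sided} or {\it two-sided} according to its position relative to $c$. Proposition \ref{qs} gives $1+|\tl t|\asymp1+|t|$. For one-sided pairs it also gives $t/\tl t\asymp1$ if $|t|\gtrsim1$, and $|t|^{1/\gamma}\lesssim|\tl t|\lesssim|t|^\gamma$ if $|t|\le1$.

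Let $G_\kappa(t)=\log|\sinh\kappa t|$ for one-sided pairs, and $G_\kappa(t)=\log\cosh\kappa t$ for two-sided pairs. Then $G_\kappa''$ equals $-\Phi_\kappa$ and $\Psi_\kappa$ respectively, where
$$\Phi_\kappa(t)=\frac{\kappa^2}{\sinh^2\kappa t},\qquad\Psi_\kappa(t)=\frac{\kappa^2}{\cosh^2\kappa t}.$$
Up to trivial functions, $G=G_1(t)$ and $G\circ F=G_\alpha(t)$. Writing $s'=s(y)$, we have
$$L=G_\alpha-G_1-\log\alpha,\qquad d\Lambda=|G_1''|\,ds\,ds',\qquad d\Lambda^*=|G_\alpha''|\,ds\,ds'.$$

Take $v=u/(ds/dx)$, so that $\LL_vt=\tl t-t$. Choose $e$ to remove the trivial part of $R$. Then on $V^2$ the functions $R$ and $R^*$ are the Taylor remainders
\begin{equation}\label{taylor}
G_\kappa(\tl t)-G_\kappa(t)-G_\kappa'(t)(\tl t-t),\qquad\kappa=1\text{ and }\kappa=\alpha .
\end{equation}
We do this at every critical point, and cut off $v$ and $e$ smoothly outside slightly larger arcs. Note that $u$ and $e$ are $O_M(1+|\log d|)$. Integrals over $V^2$ and its subsets are always summed over the critical points.

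Put $\BB[N]=\int_t^{\tl t}(\tl t-z)N(t,z)\,dz$. By (\ref{taylor}), on $V^2$ we have
$$R^*d\Lambda^*-R\,d\Lambda=\varpi\,ds\,ds',$$
where $\varpi=\BB[N_1]$ for one-sided pairs, $\varpi=\BB[N_2]$ for two-sided pairs, and
$$N_1=\Phi_1(t)\Phi_1(z)-\Phi_\alpha(t)\Phi_\alpha(z),\qquad N_2=\Psi_\alpha(t)\Psi_\alpha(z)-\Psi_1(t)\Psi_1(z).$$
We measure the nonlinearity of $h$ by
$$\ell(x,y)=\begin{cases}(u(x)-u(y))^2\,(1+\log_+(t/\tl t))&\text{for one-sided pairs,}\\(u(x)-u(y))^2&\text{for two-sided pairs.}\end{cases}$$
For one-sided pairs, $\BB[z^{-2}]=\tl t/t-1-\log(\tl t/t)$, and so
\begin{equation}\label{ell}
\BB[t^{-2}+z^{-2}]\asymp\ell/t^2 .
\end{equation}

\begin{prop}\label{pos}
We have $|\varpi|\,ds\,ds'\lesssim\ell\,d\Lambda$. Moreover $\varpi=\varpi_++\varpi_0$, where:
\begin{itemize}
\item[(I)] $\varpi_+\ge0$, and $\varpi_+\,ds\,ds'\gtrsim\ell\,d\Lambda$ for $|t|\le1$;
\item[(II)] $|\varpi_0|\lesssim e^{-|t|}$, and $\iint_{W^2}\varpi_0\,ds\,ds'\ge0$ for every measurable $W\subset V$ which is symmetric about $c$ and bounded away from $c$.
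\end{itemize}
On one-sided pairs $\varpi$ itself satisfies {\rm(I)}.
\end{prop}

\begin{proof}
The first bound follows from (\ref{ell}) and the estimates $|N_1|\lesssim\Phi_1(t)(1+t^2/z^2)$ and $|N_2|\lesssim\Psi_1(t)$.

We have $\Phi_\kappa-\Psi_\kappa=\Phi_{2\kappa}$. For $1\le\kappa\le2\alpha$,
$$-\partial_\kappa\Phi_\kappa(t)=\frac{2\kappa(\kappa t\coth\kappa t-1)}{\sinh^2\kappa t}\gtrsim e^{-C|t|}.$$
The $\kappa$-derivative of $\Phi_\kappa(t)\Phi_\kappa(z)-\Psi_\kappa(t)\Psi_\kappa(z)$ is the sum of
$$\partial_\kappa\Phi_\kappa(t)\,\Phi_{2\kappa}(z)+\partial_\kappa(\Phi_{2\kappa}(t))\,\Psi_\kappa(z)$$
and of the same expression with $t$ and $z$ exchanged. All four terms are negative. Integrating from $1$ to $\alpha$ gives
\begin{equation}\label{lower}
N_1+N_2\gtrsim(t^{-2}+z^{-2})\,e^{-C(|t|+|z|)} .
\end{equation}
Differentiating $\Phi_\kappa(t)\Phi_\kappa(z)$ gives the same bound for $N_1$. Together with (\ref{ell}), this proves the last assertion.

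The kernel $N_2$ changes sign, but it is positive definite. Indeed,
$$\widehat\Psi_\kappa(\omega)=\frac{\pi\omega}{\sinh(\pi\omega/2\kappa)},$$
so $\widehat\Psi_\alpha\ge\alpha\widehat\Psi_1$ by the convexity of $\sinh$. Therefore
$$\widehat N_2(\omega,\omega')\ge(\alpha^2-1)\widehat\Psi_1(\omega)\widehat\Psi_1(\omega').$$
For a small universal $\epsilon>0$, the kernel $N_0=N_2-\epsilon e^{-t^2-z^2}$ still has a nonnegative Fourier transform, and $N_1+N_0$ still satisfies (\ref{lower}).

Put $\varpi_0=-\BB[N_0]$ on one-sided pairs and $\varpi_0=\BB[N_0]$ on two-sided pairs. Then $\varpi_+$ equals $\BB[N_1+N_0]$ and $\BB[\epsilon e^{-t^2-z^2}]$ respectively, which gives (I). Also $|\varpi_0|\lesssim(\tl t-t)^2e^{-2|t|}\lesssim e^{-|t|}$.

Let $H_\pm(s)$ be the map $h$ on the two sides of $c$, written in the coordinate $s$. Given $s$ and $s'$, add the values of $\varpi_0$ over the four choices of sides. Since $\partial_{\tl t}^2\BB[N_0]=N_0(t,\tl t)$, the sum is
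$$\int_{H_-(s)}^{H_+(s)}\int_{H_-(s')}^{H_+(s')}N_0(s-s',z-z')\,dz'\,dz .$$
Hence
$$\iint_{W^2}\varpi_0\,ds\,ds'=\int_{\mathbb R^2}\int_{\mathbb R^2}N_0(P-P')\chi(P)\chi(P')\,dP\,dP',$$
where $\chi$ is the signed indicator function of the region between the graphs of $H_-$ and $H_+$ over $s(W)$. This is nonnegative because $\widehat N_0\ge0$.
\end{proof}

\subsection{Decomposition into scales}
Let $\Delta_n=\{(x,y)\in V^2:\mu[x,y]\le\theta_n\}$. Put
$$\eps_m=\iint_{\text{depth }m,\ |t|\le1}\ell\,d\Lambda,\qquad B_n=\sum_m\lambda^{|n-m|}\eps_m,$$
with a fixed universal $\lambda$ close enough to $1$. Let $V'$ be the middle half of $V$. Point values of $u$ are not controlled by the $\eps_m$, but averages against sufficiently spread measures are.

\begin{lem}\label{scales}
{\rm(a)} $\eps_m\lesssim1$.

{\rm(b)} To each arc $D\subset V'$ of level $n$ one can assign numbers $u_D$ and $\eps(D)$ such that
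$$\int|u-u_D|^2\,d\mathfrak m\lesssim\eps(D)$$
for every probability measure $\mathfrak m$ on $D$ which satisfies $\mathfrak m(J)\lesssim(|J|/|D|)^\gamma$ on arcs. For a family of such $D$ with bounded overlap, $\sum\eps(D)\lesssim B_n$.

{\rm(c)} The integral of $\ell\,d\Lambda$ over all pairs of depth $m$ is $O(1)$. For $m\ge n_1(M)$ it is $O(B_m)$.
\end{lem}

\begin{proof}
(a) A point $x$ of depth $k$ has $|x-c|\asymp\delta_k(c)$, so these points fill $s$-intervals of bounded length. Let $(x,y)$ have depth $m$ and $|t|\le1$. Then $k\le m+C$. If the pair is two-sided, then $m\le k$ and $\ell\lesssim1$. If it is one-sided, then $|t|\lesssim\lambda^{m-k}$ and
$$\ell/t^2\lesssim1+\bigl|\log|t|\bigr|+|t|^{\gamma-2}|\tl t| .$$
For fixed $t$, monotonicity of $h$ bounds the integral of $|\tl t|$ over a bounded $s$-interval by $C|t|$. So the points of depth $k$ contribute $O(\lambda^{m-k})$ to $\eps_m$.

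(b) Let $\eps(D)$ be the integral of $(|x-y|/|D|)^{\gamma/2}\ell\,d\Lambda$ over the pairs with $|t|\le1$ which lie within distance $C|D|$ of $D$.

For a dyadic interval $Q$ in the coordinate $\tan(x-c)$, let $u_Q$ be the mean of $u$ over its middle half. Let $Q'$ be a child of $Q$, or a neighbour of the same size. Pairs taken from the two middle halves have $|t|\le\frac12\log7<1$. Thus
$$|u_Q-u_{Q'}|^2\lesssim\eps'(Q):=|Q|^{-2}\iint_{(3Q)^2,\ |t|\le1}\ell\,dx\,dy .$$
Put $u_D=u_Q$ for some $Q$ which meets $D$ and has $|D|\le|Q|<2|D|$. Telescoping and the Cauchy--Schwarz inequality give
$$|u(x)-u_D|^2\lesssim\sum_{Q\ni x,\ |Q|<2|D|}(|D|/|Q|)^{\gamma/2}\eps'(Q).$$
The integral of this against $\mathfrak m$ is at most $C\sum(|Q|/|D|)^{\gamma/2}\eps'(Q)\lesssim\eps(D)$.

Suppose that a pair $(x,y)$ of depth $m$ contributes to $\eps(D)$. By Lemma \ref{real}(a), $m\ge n-C$ and $|D|\gtrsim\delta_n(x)$. The family contains boundedly many such $D$ of each dyadic size. So the total weight of the pair is at most
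$$C\min(1,|x-y|/\delta_n(x))^{\gamma/2}\lesssim\lambda^{|m-n|}.$$

(c) Consider the pairs of depth $m$ with $|t|>1$. They satisfy $\ell\asymp(u(x)-u(y))^2\lesssim t^2$, and
$$|x-y|\asymp\max(|x-c|,|y-c|)\asymp\delta_m(c).$$
This and (a) give the bound $O(1)$. These pairs lie in $D^2$, where $D$ is an arc of level $m-C$ about $c$, and on them $d\Lambda\lesssim|D|^{-2}dx\,dy$. Apply (b) to Lebesgue measure on $D$.
\end{proof}

\subsection{The conservation law}

\begin{prop}\label{cons}
Let $S_n=\iint_{V^2\setminus\Delta_n}\varpi\,ds\,ds'$. There is a number $S=O_M(1)$ such that
$$|S_n-S|\lesssim B_n+O_M(\lambda^n)\qquad\text{for }n\ge n_1(M).$$
\end{prop}

\begin{proof}
Choose $z$ uniformly at random in $[c_1,f^{q_n}c_1]$, and let
$$X=\{f^jz:0\le j<q_{n+1}\}.$$
Almost surely $X$ and $fX$ avoid the critical points. Their cells have measure between $\theta_n$ and $2\theta_n$. So adjacent cells are comparable, and the same is true for $FX=\phi^{-1}(fX)$.

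Put $k=FhF^{-1}$. Since $h=\tl\phi k\phi^{-1}$, we have
\begin{equation}\label{main}
E_{fX}(h)-E_X(h)=\bigl(E_{FX}(k)-E_X(h)\bigr)+\bigl(E_{\phi FX}(\tl\phi k\phi^{-1})-E_{FX}(k)\bigr).
\end{equation}
We expand both brackets by (\ref{change}), taking $v=e=0$ in the second. Let $D_j$ be the arc of $\mu$-radius $12\theta_n$ about $f^jc_1$. Call the cell of $X$ which starts at $f^jz$ {\it inner} if $D_j\subset V'$.

\smallskip
{\it Step 1. The regular terms.} Consider a pair at small distance $\delta$. In the first bracket assume that it is at distance at least $r/4$ from the critical set. Let $\tl\delta$ be the distance between its images under $h$ in the first bracket, and under $k=\tl\phi^{-1}h\phi$ in the second. These homeomorphisms and their inverses are H\"older. We claim that
\begin{gather*}
R=O_M(1+|\log\delta|+\tl\delta/\delta),\qquad R^*-R=O_M(\delta^{1+\nu}+\tl\delta^{1+\nu}),\\
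e^{-2L}-1=O_M(\delta^{1+\nu}).
\end{gather*}
For the second bracket this follows from the bound on $K_\phi$. For the first, $L$ is smooth here and vanishes to second order on the diagonal, while $v(x)-v(y)=O_M(\delta+\tl\delta)$. Hence $\LL_vL=O_M(\delta^2+\delta\tl\delta)$, and the claim follows.

Thus the density of $R^*d\Lambda^*-R\,d\Lambda$ is $O_M(\delta^{\gamma-2}(\delta+\tl\delta))$. For fixed $\delta$, the integral of $\tl\delta$ in $x$ is $O(\delta)$. So the regular pairs with $\delta<\epsilon$ contribute $O_M(\epsilon^\gamma)$. Away from the diagonal the density has at most logarithmic singularities.

By (\ref{wstar}) and (\ref{beta}), a non-inner cell of the first bracket, or any cell of the second, has $\beta_i=O_M(|I_i|^\gamma(|I_i|+|\tl I_i|))$, where $\tl I_i$ is its image. These terms add up to $O_M(\lambda^n)$. We conclude that the right side of (\ref{main}) equals
\begin{equation}\label{right}
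\iint_{\Omega_X\cap V^2}\varpi\,ds\,ds'+\sum_{\text{inner}}\beta_i-S+O_M(\lambda^n),
\end{equation}
where $S=O_M(1)$ does not depend on $n$ or $z$.

The complement of $\Omega_X$ in $V^2$ lies between $\Delta_n$ and $\Delta_{n-4}$, up to a null set. By Proposition \ref{pos} and Lemma \ref{scales}(c), the integral in (\ref{right}) is $S_n+O(B_n)$.

\smallskip
{\it Step 2. The inner cells.} Let $I_i$ be an inner cell and $D$ its arc $D_j$. We claim that
\begin{equation}\label{inner}
|\beta_i|\lesssim\langle(u(x)-u(y))^2\rangle_i+\eps(D).
\end{equation}
Suppose first that $d([a_i,b_i])<|[a_i,b_i]|$. Then every chord is two-sided or has $|t|,|\tl t|\gtrsim1$. By (\ref{taylor}), $|R|+|R^*|\lesssim(\tl t-t)^2$, and (\ref{inner}) follows from (\ref{beta}).

Otherwise the chords are one-sided, with $|t|\asymp|I_i|/d(I_i)$. Since $\Phi_1-\Phi_\alpha$ is bounded, we have $|R^*-R|\lesssim(\tl t-t)^2$, and (\ref{wstar}) gives $|I_i||w_i^*-w_i|\lesssim t^2$. By (\ref{ell}), $|R|\lesssim\ell/t^2$. Hence $|\beta_i|\lesssim\langle\ell\rangle_i$.

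By quasisymmetry, the values of $t/\tl t$ on all pairs of length $\asymp|I_i|$ in $[a_i,b_i]$ are comparable. If they are bounded, then $\ell\lesssim(u(x)-u(y))^2$. If they are large, then $\ell\asymp t^2\log(t/\tl t)$ on all these pairs, and
$$\langle\ell\rangle_i\lesssim\iint_{I_{i-1}\times I_{i+1}}\ell\,d\Lambda\lesssim\eps(D).$$
This proves (\ref{inner}).

\smallskip
{\it Step 3. The left side.} The set $fX$ is obtained from $X$ by moving the single point $z$ to $f^{q_{n+1}}z$. This does not change its place in the cyclic order. By Lemma \ref{null}, the left side of (\ref{main}) is $(\EE_{fX}-\EE_X)(R)$, where $R$ is the function from the first bracket.

By (\ref{def}), $\EE_{fX}-\EE_X$ is a signed measure of bounded mass, carried by pairs of length $\asymp\delta_n(c_1)$ in $D_0$. Its marginals are bounded by a constant times the sum of normalized Lebesgue measure on $D_0$ and unit masses at the points of $(X\cup fX)\cap D_0$. On these pairs $|R|\lesssim(u(x)-u(y))^2$, as in the first case of Step 2.

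\smallskip
{\it Step 4. Averaging.} In Steps 2 and 3, each endpoint of a pair either has density $O(1/|D|)$ on the relevant arc $D$, or is one of boundedly many points $f^jz\in D$ with $j\le q_{n+1}$. By Lemma \ref{real}(b), the distribution of $f^jz$ satisfies the hypothesis of Lemma \ref{scales}(b). The arcs $D_j$ have bounded overlap. So the expectation of
$$\sum_{\text{inner}}|\beta_i|+|E_{fX}(h)-E_X(h)|$$
is $O(B_n)$. Since $S_n-S$ does not depend on $z$, the proposition follows from (\ref{main}) and (\ref{right}).
\end{proof}

\subsection{Proof of the Local Rigidity Theorem}
Let $W_n$ be the symmetric arc about $c$ of measure $\theta_n$. Then $W_n^2\subset\Delta_n$ and $|W_n|\asymp\delta_n(c)$.

We first show that $\sum\eps_m$ converges. Compare the sets $V^2\setminus\Delta_n$ and $(V\setminus W_n)^2$. Pairs in the first but not the second have exactly one point in $W_n$. Pairs in the second but not the first lie in a bounded range of $(s,s')$, or satisfy $|t|\lesssim\lambda^{n-k}$, where $k\le n$ is the depth of $x$. So $e^{-|t|}$ has bounded integral over the symmetric difference. Proposition \ref{pos}, with $W=V\setminus W_n$, gives
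$$S_n\ge C^{-1}\sum_{m<n}\eps_m-C .$$
On the other hand $S_n=O_M(1)$, by Proposition \ref{cons} and Lemma \ref{scales}(a). Hence $\sum\eps_m=O_M(1)$.

It follows that $B_n\to0$ and, by Lemma \ref{scales}(c), that $\varpi$ is integrable on $V^2$. By Proposition \ref{cons} its integral is $S$, and therefore
$$\Bigl|\iint_{\Delta_n}\varpi\,ds\,ds'\Bigr|\lesssim B_n+O_M(\lambda^n).$$
We bound this integral from below. Applying Proposition \ref{pos} to $W_n\setminus W_{n'}$ and letting $n'\to\infty$, we see that the integral of $\varpi$ over $W_n^2$ is at least that of $\varpi_+$. On the one-sided pairs of $\Delta_n\setminus W_n^2$, the function $\varpi$ itself satisfies (I). The two-sided pairs of $\Delta_n\setminus W_n^2$ have depth between $n$ and $n+C$, so they contribute $O(B_n)$ to the integrals of both $|\varpi|\,ds\,ds'$ and $\ell\,d\Lambda$. Altogether,
\begin{equation}\label{hole}
\sum_{m\ge n}\eps_m\le C\sum_m\lambda^{|n-m|}\eps_m+O_M(\lambda^n),\qquad n\ge n_1 .
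\end{equation}

Multiply (\ref{hole}) by $e^{\epsilon n}$, where $e^\epsilon<\lambda^{-1/2}$, and sum over $n_1\le n\le n'$. With $\Xi=\sum_m\eps_me^{\epsilon\min(m,n')}$ this gives
$$\epsilon^{-1}\Xi\le C'\Xi+O_M(1),$$
where $C'$ is universal and does not depend on $\epsilon$. Take $\epsilon<1/(2C')$ and let $n'\to\infty$. We find that $\eps_m$, and hence $B_m$, is $O_M(\lambda^m)$ for a universal $\lambda<1$.

By Lemma \ref{scales}(b), the mean square deviation of $u$ from a constant on $W_n$ is $O_M(\lambda^n)$. Since $|W_{n+1}|\asymp|W_n|$, these constants converge geometrically to a limit $u_*=O_M(1)$. The function $s+u$ increases with $s$ on each side of $c$. So if $|u(x)-u_*|\ge\epsilon$ with $\epsilon\le1$, then $|u-u_*|\ge\epsilon/2$ on an adjacent $s$-interval of length $\epsilon/2$. Therefore $u(x)=u_*+O_M(|x-c|^\beta)$ for a universal $\beta>0$.

As $\tan(hx-c)=e^{2u(x)}\tan(x-c)$, the theorem follows, with constants uniform in $\CC_M$. \qed

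\section{Conclusions}

\noindent{\it Proof of Theorem B.}
In the coordinates of $\RR^nf$ and $\RR^n\tl f$, the map $h$ differs from the identity by $O_M(\lambda^n)$ on bounded sets. It conjugates the two pairs, which are uniformly Lipschitz by Lemma \ref{real}(b). So their distance is $O_M(\lambda^n)$. \qed

\medskip
\noindent{\it Proof of Theorem C.}
Let $U_n=U_n(x)$ be the arc of $\mu$-radius $4\theta_n$ about $x$. Say that a map is {\it $\epsilon$-M\"obius} on an arc if, after rescaling the arc and its image to unit length, it is uniformly within $O_M(\epsilon)$ of a M\"obius map with distortion $O_M(1)$. Define {\it $\epsilon$-affine} in the same way. In Steps 1 and 2 we take $\Gamma=e^{\epsilon n}$ with a small universal $\epsilon>0$, chosen anew in each step.

\smallskip
{\it Step 1: $h$ is $\lambda^n$-M\"obius on $U=U_n$.} Let $i\ge0$ be the first time at which $d(f^iU)\le\Gamma|f^iU|$. Then $i<q_{n+1}$. By Lemma \ref{real}(d), the sum $E$ of Lemma \ref{smooth} is $O(\Gamma^{-1/2})$ for $f^i|U$. By quasisymmetry, it is $O_M(\Gamma^{-\gamma})$ for $\tl f^i|hU$. Both maps therefore distort cross-ratios by exponentially small amounts, and are $\lambda^n$-M\"obius. By the Local Rigidity Theorem, $h$ is $\Gamma^{1+\beta}|f^iU|^\beta$-affine on $f^iU$. This error is exponentially small if $\epsilon$ is small. Now use $h=\tl f^{-i}\circ h\circ f^i$.

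\smallskip
{\it Step 2: $h$ is $\lambda^n$-affine on $U_n$.} Let $k<n$ be the largest index with $\delta_k(x)\ge\Gamma\delta_n(x)$. By Lemma \ref{real}(a), $k\ge n/2$. If $\delta_k(x)\le\Gamma^3\delta_n(x)$, restrict the M\"obius approximation from $U_k$ to $U_n$. This shows that $h$ is $(\Gamma^{-1}+\Gamma^3\lambda^{n/2})$-affine on $U_n$.

Otherwise $\delta_k(x)>\Gamma^2\delta_{k+1}(x)$. By (\ref{yoc}), $m(x)\gtrsim\Gamma$ for the map $T=f^{q_{k+1}}$. By (\ref{fine}), the mean slopes of $h$ on $[T^{-1}x,x]$ and $[x,Tx]$ agree up to a factor $1+O(\Gamma^{-\nu})$. So the M\"obius approximation on $U_{k+1}$ is $(\Gamma^{-\nu}+\lambda^{n/2})$-affine. Since $|U_{k+1}|\lesssim\Gamma|U_n|$, the map $h$ is $(\Gamma^{-\nu}+\Gamma\lambda^{n/2})$-affine on $U_n$.

\smallskip
{\it Step 3: $h_{n+1}/h_n=1+O_M(\lambda^n)$.} Let $\epsilon_n=\lambda^n$ be the error in Step 2. For an arc $J\subset U_n(x)$,
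$$|hJ|/|J|=h_n(x)\bigl(1+O_M(\epsilon_n\delta_n(x)/|J|)\bigr).$$
If $m(x)\le\epsilon_n^{-1/3}$, apply this to $J=[x,f^{q_{n+1}}x]$. By (\ref{yoc}) the error is $O_M(\epsilon_n^{1/3})$. Otherwise apply it to an arc $I_j$ of the passage through $x$ with $m_j\asymp\epsilon_n^{-1/3}$, and then use (\ref{fine}). The error is $O_M(\epsilon_n^{\nu/3})$.

\smallskip
Thus the continuous functions $\log h_n$ converge uniformly, and $h_n\to h_\infty>0$. Cutting an arc $J$ along an orbit of $f^{q_n}$ and letting $n\to\infty$ gives $|hJ|=\int_Jh_\infty$. Hence $h$ is a $C^1$ diffeomorphism.

By Steps 2 and 3, $h'$ oscillates by $O_M(\lambda^n)$ on $U_n(x)$. By (\ref{yoc}), $\delta_{n+1}\gtrsim\delta_n/r_{n+1}^2$, and so $1/\delta_n=O_M(C^nq_{n+1}^2)$. If $\log q_n=O(n)$, the radius of $U_n(x)$ decays at most exponentially, and $h'$ is H\"older. This condition holds almost everywhere by the Khinchin--L\'evy theorem. \qed

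\medskip
\noindent{\it Proof of Theorem A.}
Now there is one critical point, placed at $0$. We first turn renormalizations into circle maps.

Let $f\in\CC_M$, $n\ge n_0(M)$ and $\RR^nf=(\eta,\xi)$. Glue the ends of $[\eta(0),\xi\eta(0)]$ by $\xi$. The maps $\xi\circ\eta$ on $[\eta(0),0]$ and $\eta$ on $[0,\xi\eta(0)]$ induce a critical circle map of the quotient. The nonzero critical points of these iterates are at $\mu$-distance at least $\theta_{n+1}$ from the respective intervals. So Lemma \ref{smooth} gives universal $C^{2+\nu}$ bounds for the gluing map, for the two branches away from $0$, and for the factor following $F$ near $0$.

Hence, in a suitably oriented coordinate with universal $C^{2+\nu}$ bounds, the induced map is some $f^{(n)}\in\CC_{M_0}$, where $M_0$ is universal and $\rho(f^{(n)})=\rho(\RR^nf)$. Its closest return maps are those of $f$, written in this coordinate. So $\dist(\RR^kf^{(n)},\RR^{n+k}f)\lesssim\lambda^k$. Theorem B for $\CC_{M_0}$ now gives
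\begin{equation}\label{unif}
\dist(\RR^{n+k}f,\RR^{\tl n+k}\tl f)\lesssim\lambda^k\quad\text{if }\rho(\RR^nf)=\rho(\RR^{\tl n}\tl f)\text{ and }n,\tl n\ge n_0(M).
\end{equation}

Given $\mathbf r\in\Sigma$, let $f_k$ be a map of the form $F+\mathrm{const}$ with rotation number $[r_{-k},r_{-k+1},\ldots]$. By (\ref{unif}), the sequence $\RR^kf_k$ is Cauchy. Let $\zeta_{\mathbf r}$ be its limit. Then also $\RR^{k+j}f_k\to\zeta_{\sigma^j\mathbf r}$.

By Lemma \ref{real}(c), the points $\eta^{r_0}(1)$ and $\eta^{r_0+1}(1)$ of the approximating pairs stay away from $0$. So the height passes to the limit, and $\RR\zeta_{\mathbf r}=\zeta_{\sigma\mathbf r}$. The real bounds give precompactness of $\mathcal I$. If $\rho(f)=\rho(\zeta_{\mathbf r})$, apply (\ref{unif}) to $f$ and $f_k$ and let $k\to\infty$. This gives $\dist(\RR^nf,\RR^n\zeta_{\mathbf r})=O_M(\lambda^n)$.

It remains to describe the limit pairs and to show that $\zeta_{\mathbf r}$ determines $\mathbf r$. For $f=f_k$ write $f^{q_{k-1}}=\Theta_k^{-1}\circ F$. The map $\Theta_k$ is a diffeomorphism on the open arc
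$$Y_k=\bigl(f^{q_{k-2}}(0),\ f^{q_{k-1}-q_{k-2}}(0)\bigr),$$
whose ends are the nearest critical values of $\Theta_k^{-1}$. After rescaling, Lemmas \ref{real}(b) and \ref{smooth} give $C^{2+\nu}$ bounds on compact subsets of $Y_k$. So along a subsequence $\Theta_k$ converges in $C^1$, on compact subsets, to a diffeomorphism $\Theta$ of an interval $Y$. The second map of $\zeta_{\mathbf r}$ is $\xi=\Theta^{-1}\circ P_\alpha$.

We show that $\Theta$ is analytic, which is a form of the classical convergence to the Epstein class. By Loewner's theorem \cite{Do}, the kernel $\exp(K_g/2)$ of a $C^1$ diffeomorphism $g$ is positive semidefinite if and only if $g$ extends to a holomorphic self-map of the upper half-plane. The map $\Theta_k$ is a composition of branches of $x\mapsto x^{1/\alpha}$ (possibly reflected), and of uniformly smooth diffeomorphisms of short arcs with bounded overlap. The kernels of the former are positive semidefinite, and so is their product. The product of the kernels of the latter tends to $1$. Hence $\Theta$ is analytic on $Y$. The same argument applies to $\eta$, so $\zeta_{\mathbf r}$ has exponent $\alpha$.

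Let $y_-$ be the negative endpoint of $Y$, that is, the limit of the rescaled points $f^{q_{k-2}}(0)$. The last factor $f^{q_{k-2}}$ of $\Theta_k^{-1}$ has a critical point over this endpoint. So Lemma \ref{real}(b) gives
$$|y-y_-|\lesssim|\Theta(y)-\Theta(y_-)|^\alpha ,$$
and $\Theta$ does not continue analytically through $y_-$. Thus $\xi$ determines $y_-$, and also its own extension to $[y_-,0]$.

The number $r_{-1}$ is then the unique $j$ with $\xi^j(y_-)=\eta(0)$. The pair $\zeta_{\sigma^{-1}\mathbf r}$ is the rescaling of $(\xi|[y_-,0],\ \xi^{-j}\circ\eta)$. By induction $\zeta_{\mathbf r}$ determines all $r_i$ with $i<0$, and its rotation number determines the rest. \qed

\end{document}
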